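\documentclass[11pt]{article}

\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\def\qed{ $\sqcup\!\!\!\!\sqcap$}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\PS}{\mathrm{PSPACE}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{\textbf{Generating hyperbolic \\ 3--manifold groups by their surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct a closed, orientable, hyperbolic 3--manifold whose fundamental group has a PSPACE--hard subgroup membership problem. It is PSPACE--hard even to decide whether a given list of words generates the group. We also show that every closed hyperbolic 3--manifold group has subgroups of finite index at least $2^n$ that are generated by $O(n)$ words of length $O(n)$.
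\end{abstract}

\section{Introduction}

The \emph{membership problem} for a finitely generated group asks whether a given word lies in the subgroup generated by a given finite list of words. The \emph{generation problem} asks whether that subgroup is the whole group. Both are solvable in polynomial time for free groups (see \cite{St}, \cite{AM}) and for surface groups \cite{Sch}, while Rips \cite{Rips} found word hyperbolic groups with undecidable membership problem. For a closed hyperbolic 3--manifold group, membership is decidable because finitely generated subgroups are separable \cite{Ag}. Friedl--Wilton \cite{FW} extended decidability to all 3--manifold groups.

These algorithms are searches that come with no useful bound on their running time. They leave open whether dimension three admits a polynomial time algorithm, as dimensions one and two do (see \cite{AFW}, \cite{Loh} for surveys of the two subjects). We show that it does not, unless $\mathrm{P}=\PS$. A sharper statement is given in Theorem \ref{precise}.

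\begin{theorem}\label{main}
There is a closed, orientable, hyperbolic $3$--manifold $M$ such that the membership problem and the generation problem for $\pi_1(M)$ are both $\PS$--hard.
\end{theorem}

The group is fixed here, and the input words are written out letter by letter. To our knowledge, the best lower bound previously available for a hyperbolic 3--manifold group was P--hardness, which is inherited from free subgroups \cite{AM}. Kharlampovich--Miasnikov--Weil \cite{KMW} extended Stallings' folding algorithm to quasiconvex subgroups of hyperbolic groups. In \S 4 we show, with no assumption from complexity theory, that the graphs produced by any such algorithm can have superpolynomial size in \emph{every} closed hyperbolic 3--manifold group.

McReynolds--Reid \cite{MR} showed that the surface subgroups of a closed hyperbolic 3--manifold determine it up to finite ambiguity. They observe that a virtual fiber determines the bundles that contain it, up to taking powers of the monodromy. These bundles have unbounded volume but bounded rank, and finiteness follows by comparing two different virtual fibers. We also work with virtual fibers, and use them to compress information. We build a virtual fiber of polynomial genus, together with one short word that acts on part of the fiber as an exponentially large power of a fixed mapping class. This power carries out a computation. If the computation rejects, the word normalizes the fiber group, and together they generate a subgroup of exponentially large index. If it accepts, pieces of two different fibers are forced into the same place, and everything is generated.

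Several ingredients are adapted from elsewhere. The exponential change of speed along our fiber is modeled on the spirality of surfaces in non-geometric 3--manifolds, studied by Rubinstein--Wang \cite{RW} and Liu \cite{Liu}. Kuperberg--Samperton \cite{KS} simulated reversible circuits by mapping classes acting on finite quotients of surface groups. In their work the mapping class is the input, whereas ours is fixed. Computing products by commutators is due to Barrington \cite{Bar}. Making a bundle hyperbolic by branching over a curve transverse to the fibers is a standard device (compare \cite{BW}).

We prove hardness only for the manifolds that we construct, and we prove no upper bound. So the following remains open.

\smallskip\smallskip

\noindent \textbf{Question.}
\textsl{Is the membership problem $\PS$--complete for every closed hyperbolic 3--manifold group?}

\section{Notation and Preliminaries}

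Hardness is meant with respect to polynomial time many--one reductions. It does not depend on the finite generating set chosen for the group. We write $F_5$ for the free group of rank five, and we let $Z$ be the boundary of a genus five handlebody with an open disk removed. Inclusion into the handlebody gives a surjection $\nu\colon\pi_1(Z)\to F_5$ that kills $\partial Z$. The topological facts we need are collected in the next theorem.

\begin{theorem}\label{summary}
\mbox{}
\begin{itemize}
\item[(a)] For every automorphism $\alpha$ of $F_5$ there is an orientation preserving diffeomorphism $\phi$ of $Z$, equal to the identity near $\partial Z$, with $\nu\circ\phi_*=\alpha\circ\nu$.
\item[(b)] Let $E$ be an orientable bundle over the circle whose fiber is a closed orientable surface of genus at least two. There is a knot $L\subset E$, meeting each fiber once and transversely, such that the orbifold obtained by giving $L$ cone angle $\pi$ is finitely covered by a closed, orientable, hyperbolic 3--manifold.
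\item[(c)] Every closed, orientable, hyperbolic 3--manifold has a finite cover $E$ that fibers over the circle and contains disjoint, closed, orientable, quasi-Fuchsian surfaces $\Sigma_0,\Sigma_1$ such that $\pi_1(E)$ retracts onto a subgroup $\pi_1(\Sigma_0)*\pi_1(\Sigma_1)$.
\end{itemize}
\end{theorem}

\noindent {\bf Proof:}~Part (a) is classical \cite{Gr}.

For (b), let the monodromy $f$ fix a point $o$ of the fiber $F$. The point-pushing subgroup of the mapping class group of $(F,o)$ is normal and contains pseudo-Anosov classes \cite{Kra}, hence infinitely many independent ones. So it contains a pseudo-Anosov class $\psi$ whose repelling lamination is not the image under $f$ of its attracting lamination. By north--south dynamics, $\psi^kf$ is pseudo-Anosov on $(F,o)$ for large $k$. Its mapping torus is $E$, and we let $L$ be the suspension of $o$. Make $o$ a cone point of order two, and lift $\psi^kf$ to a characteristic finite surface cover. The lift is pseudo-Anosov, so its mapping torus is hyperbolic \cite{Th}.

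For (c), begin with a fibered cover \cite{Ag} and a quasi-Fuchsian surface subgroup of it \cite{KM}. By Klein combination, this subgroup and a distant conjugate generate their free product. The free product is quasiconvex, and the corresponding cover contains disjoint embedded surfaces representing the two factors. Quasiconvex subgroups are separable and are virtual retracts (\cite{Ag}, \cite{HW}). Hence some finite cover contains both surfaces disjointly \cite{Sc} and admits the retraction.\qed

\smallskip\smallskip

A \emph{Toffoli gate} on $\mathbf{F}_2^m$ replaces one bit $s_i$ by $s_i+s_{i'}s_{i''}$, where $i\notin\set{i',i''}$. A \emph{Toffoli circuit} is a finite sequence of such gates. We use two standard facts about reversible computation.

\begin{itemize}
\item Let $\mathcal{L}\in\PS$. From an input $\iota$ one can compute, in polynomial time, a string $c_0\in\set{0,1}^k$ and Boolean circuits for a permutation $\pi$ of $\set{0,1}^k$, for $\pi^{-1}$, and for a subset $\mathrm{Acc}$, such that $\iota\in\mathcal{L}$ if and only if the $\pi$--orbit of $c_0$ meets $\mathrm{Acc}$. Indeed, $\mathcal{L}$ is decided in polynomial space by a reversible machine \cite{LMT}. Its step map becomes a permutation once we add a direction bit that flips when no further step is possible.
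\item From Boolean circuits for a permutation $\Psi$ and its inverse one can compute, in polynomial time, a Toffoli circuit that applies $\Psi$, using auxiliary bits that start at prescribed values and are restored to them (\cite{Ben}, \cite{Tof}).
\end{itemize}

\begin{lemma}\label{ClockLemma}
Fix $\mathcal{L}\in\PS$ and a positive integer $D$. Given an input $\iota$ and an integer $n_0$ in unary, one can compute in polynomial time an integer $n_1\geq n_0$ in unary, a Toffoli circuit $R$ on $\mathbf{F}_2^m$, and $s\in\mathbf{F}_2^m$ with $s_1=1$, such that the following holds for $T_1=2^{n_1}D$. If $\iota\notin\mathcal{L}$, then $R^{T_1}(s)=s$. If $\iota\in\mathcal{L}$, then the first bit of $R^{T_1}(s)$ is $0$.
\end{lemma}

\noindent {\bf Proof:}~Put $J=2^k$ and $n_1=\max\set{n_0,k+2}$. Let $\pi'$ be the permutation of $\set{0,1}^k\times\mathbf{Z}/2J$ that adds one to the second coordinate if the first lies in $\mathrm{Acc}$, and then applies $\pi$ to the first. Starting from $(c_0,0)$, the second coordinate is non-zero after $J$ steps exactly when $\iota\in\mathcal{L}$.

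Adjoin a flag bit and a clock $j\in\set{0,\dots,T_1-1}$. Let $\Psi$ apply $\pi'$ if $j<J$, and apply $\pi'^{-1}$ if $J<j\leq 2J$. If $j=J$ and the second coordinate is non-zero, let it flip the flag. In all cases, let it then advance the clock modulo $T_1$. On strings that encode no clock value, let $\Psi$ be the identity. Both $\Psi$ and $\Psi^{-1}$ have circuits of polynomial size.

Start from $(c_0,0)$ with flag $1$ and clock $0$. After $T_1$ steps everything is restored, except that the flag is $0$ when $\iota\in\mathcal{L}$. We take $R$ to be a Toffoli circuit for $\Psi$, with the flag as first bit.\qed

\section{Proof of Theorem \ref{main}}

Theorem \ref{main} is an immediate consequence of the following statement.

\begin{theorem}\label{precise}
There are a closed, orientable, hyperbolic 3--manifold $M$ and an element $w\in\pi_1(M)$ with the following property. For each $\mathcal{L}\in\PS$, a polynomial time algorithm converts an input $\iota$ into a list of words generating a subgroup $H_\iota$ of finite index in $\pi_1(M)$, such that
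\begin{itemize}
\item[(a)] if $\iota\in\mathcal{L}$, then $H_\iota=\pi_1(M)$;
\item[(b)] if $\iota\notin\mathcal{L}$, then $w\notin H_\iota$ and $H_\iota$ has index at least $2^{|\iota|}$.
\end{itemize}
\end{theorem}

The manifold $M$ will cover an orbifold, which we now describe. Let $x_1,x_2,y_1,y_2,z$ be a basis of $F_5$. Let $\alpha$ be the automorphism that fixes $y_1,y_2,z$ and satisfies
\[ \alpha(x_1)=zx_2z^{-1},\qquad \alpha(x_2)=z\,x_1\,[\,y_1x_2y_1^{-1},\,y_2x_2y_2^{-1}\,]\,z^{-1}. \]
Let $\phi$ be given by Theorem \ref{summary} (a). Let $Z_1$ be a torus with one hole. Let $Z_0$ be the boundary connected sum of $Z$ with another torus with one hole, and extend $\phi$ to $Z_0$ by the identity.

Give the 3--torus coordinates $u_1,u_2,u_3\in\mathbf{R}/\mathbf{Z}$. The circles
\[ \set{u_2=0,~u_3=0},\qquad \set{u_2=u_1,~u_3=1/2} \]
are disjoint, and each meets every fiber of $u_1$ once. Replace a tubular neighborhood of the first by the mapping torus of $\phi$ on $Z_0$, and one of the second by $Z_1\times S^1$, matching the boundaries of the fibers. The result is a closed, orientable bundle $E$ over the circle. Let $F$ be the fiber over $0$, and let $\tau$ be the closed 1--form on $E$ that extends $du_1$ and defines the fibration.

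After adding an exact form, $du_2$ vanishes near the first tube and equals $du_1$ near the second. It therefore extends to a closed 1--form $\eta$ on $E$, with integral periods, that equals $0$ on the first inserted piece and $\tau$ on the second. Choose non-separating curves $c_0\subset Z_0\setminus Z$ and $c_1\subset Z_1$ in the two tori with one hole. They sweep out disjoint tori $\Sigma_i=c_i\times S^1$, whose complement $X$ is connected.

Take a base point $p\in F\cap X$ close to $c_0$, and let $t$ be the loop $\set{p}\times S^1$. Collapsing $F\setminus Z$ to a point extends $\nu$ to $\pi_1(F)$. After replacing $\phi$ by its inverse if our conventions require it, we have
\begin{equation}\label{conj}
\nu(tgt^{-1})=\alpha(\nu(g))\quad\hbox{for all }g\in\pi_1(F).
\end{equation}

Finally, let $L\subset E$ be given by Theorem \ref{summary} (b), chosen to miss $t$, and let $\Gamma$ be the fundamental group of the resulting orbifold. There is a surjection $\Gamma\to\pi_1(E)$, and we also write $t$ for the element of $\Gamma$ given by that loop. We will prove the following result about $\Gamma$.

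\begin{theorem}\label{orbifold}
Fix $\mathcal{L}\in\PS$. Given an input $\iota$ and an integer $n_0$ in unary, one can compute in polynomial time a list of words generating a subgroup $H<\Gamma$ with the following properties. If $\iota\in\mathcal{L}$, then $H=\Gamma$. If $\iota\notin\mathcal{L}$, then $H$ has finite index and $t^j\notin H$ for $0<j<2^{n_0}$.
\end{theorem}

This implies Theorem \ref{precise}. Let $M$ be a hyperbolic manifold that finitely covers the orbifold, and choose $k\geq 1$ with $w=t^k\in\pi_1(M)$. Take $n_0=|\iota|+k+1$ and put $H_\iota=H\cap\pi_1(M)$. Since $\pi_1(M)$ has fixed finite index in $\Gamma$, the Reidemeister--Schreier procedure finds generators of $H_\iota$ in polynomial time. When $\iota\notin\mathcal{L}$, none of $w,w^2,\dots,w^{2^{|\iota|}}$ lies in $H_\iota$, and (b) follows.

\smallskip\smallskip

\noindent {\bf Proof of Theorem \ref{orbifold}:}~We first show that iterating the fixed automorphism $\alpha$ simulates any Toffoli circuit.

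\begin{lemma}\label{CircuitLemma}
Given a Toffoli circuit $R$ on $\mathbf{F}_2^m$, there are a power of two $P$, a finite set $\Omega$, a point $\omega\in\Omega$, and homomorphisms $\rho_s\colon F_5\to\Sym(\Omega)$ for $s\in\mathbf{F}_2^m$, such that
\[ \rho_s\circ\alpha^P=\rho_{R(s)}, \]
and such that $\rho_s(x_2)$ fixes $\omega$ if and only if $s_1=0$. The numbers $P$ and $|\Omega|$ are polynomial in the size of $R$, and $\rho_s$ is computable from $R$ and $s$ in polynomial time.
\end{lemma}

\noindent {\bf Proof:}~Let $\varepsilon_1,\dots,\varepsilon_m$ be the standard basis. By a \emph{round} we mean either the swap $(s,s')\mapsto(s',s)$ of $\mathbf{F}_2^m\times\mathbf{F}_2^m$, or the map
\[ (s,s')\longmapsto(s',~s+s'_{i'}s'_{i''}\,\varepsilon_i) \]
associated to an arbitrary triple $(i,i',i'')$. If $i\notin\set{i',i''}$, then the rounds $(i,i',i'')$, $(i,i,i)$, $(i,i',i'')$, followed by a swap, send $(0,s)$ to $(0,s+s_{i'}s_{i''}\varepsilon_i)$. So there is a sequence of $P$ rounds sending $(0,s)$ to $(0,R(s))$ for all $s$. Adding pairs of swaps, we may take $P$ to be a power of two. Number the rounds by $\mathbf{Z}/P$, starting at $0$.

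Let $e_{ij}\in\GL_3(\mathbf{F}_2)$ be the elementary matrices and put $e=e_{13}$. Choose permutation matrices $q_1,q_2$ that conjugate $e$ to $e_{12}$ and $e_{23}$ respectively. Since $[e_{12},e_{23}]=e$, we have
\begin{equation}\label{and}
[\,q_1e^aq_1^{-1},\,q_2e^bq_2^{-1}\,]=e^{ab}\quad\hbox{for }a,b\in\mathbf{F}_2.
\end{equation}
Let $I=\set{1,\dots,m}\times\mathbf{Z}/P$ and $\Omega=I\times\mathbf{F}_2^3$. We call $\set{1,\dots,m}\times\set{j}$ the $j$th \emph{layer} of $I$. For $f\colon I\to\mathbf{F}_2$, let $e^f$ be the permutation $(\mathbf{i},v)\mapsto(\mathbf{i},e^{f(\mathbf{i})}v)$.

We next define permutations $\sigma_1,\sigma_2$ of $I$ and functions $k_1,k_2\colon I\to\GL_3(\mathbf{F}_2)$. If round $j$ has triple $(i,i',i'')$, let $\sigma_1$ exchange $(i,j)$ with $(i',j)$, let $\sigma_2$ exchange $(i,j)$ with $(i'',j)$, and put $k_\mu(i,j)=q_\mu$. All other points are fixed, and all other values of $k_\mu$ are $1$. For $f,f'\colon I\to\mathbf{F}_2$, define $\rho_{f,f'}$ by sending $x_1$ to $e^f$, $x_2$ to $e^{f'}$, and
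\[ y_\mu\hbox{ to }~(\sigma_\mu(\mathbf{i}),v)\mapsto(\mathbf{i},k_\mu(\mathbf{i})v),\qquad z\hbox{ to }~(i,j,v)\mapsto(i,j+1,v). \]

The element $y_\mu x_2y_\mu^{-1}$ acts over $\mathbf{i}$ by $k_\mu(\mathbf{i})\,e^{f'(\sigma_\mu(\mathbf{i}))}\,k_\mu(\mathbf{i})^{-1}$. By (\ref{and}), the commutator in the definition of $\alpha$ acts over $(i,j)$ by $e^{f'(i',j)f'(i'',j)}$ when round $j$ has triple $(i,i',i'')$. Over every other point it is a commutator of powers of $e$, and so acts trivially. Hence $\rho_{f,f'}\circ\alpha=\rho_{g,g'}$, where $(g,g')$ on layer $j+1$ is the result of applying round $j$ to $(f,f')$ on layer $j$.

Let $\rho_s=\rho_{0,f'}$, where $f'$ equals $s$ on layer $0$ and vanishes elsewhere. Every round fixes $(0,0)$, so $\rho_s\circ\alpha^P=\rho_{R(s)}$. We take $\omega=(1,0,v)$, where $v$ is a vector moved by $e$.\qed

\smallskip\smallskip

We now produce an exponentially large power of $t$ from a short word. This step will be used again in \S 4, so we carry it out in greater generality. A \emph{gear system} on a closed, orientable 3--manifold $E$ consists of
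\begin{itemize}
\item disjoint, closed, connected, orientable surfaces $\Sigma_0,\Sigma_1$ whose union has connected complement $X$;
\item closed 1--forms $\tau,\eta$ with integral periods, such that $\tau$ is exact on neither surface, $\eta=0$ near $\Sigma_0$, and $\eta=\tau$ near $\Sigma_1$;
\item a vector field $V$ with $\tau(V)=1$.
\end{itemize}
The manifold $E$ constructed above carries a gear system, and there we choose $V$ to be tangent to $L$.

Let $\widetilde\Sigma_i$ be the infinite cyclic cover of $\Sigma_i$ on which $\tau$ becomes exact. Let $d_i\mathbf{Z}$ be the group of periods of $\tau$ on $\Sigma_i$, with $d_i>0$. Choose a path $\delta$ from $\Sigma_0$ to $\Sigma_1$ with $\int_\delta\tau=0$. Adding to $\eta$ the differential of a function that is constant near each $\Sigma_i$, we arrange that $\int_\delta\eta=0$ as well. Let $\tau_i$ be the primitive of $\tau$ on $\widetilde\Sigma_i$ that vanishes at a chosen lift of the endpoint of $\delta$. By general position, we may assume that $0$ is a regular value of each $\tau_i$. In our example we take $\delta\subset F$, so that $\set{\tau_i=0}$ is a lift of $c_i$. Fix an even integer $N>\max|\eta(V)|$.

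A \emph{wall} in a cover of $E$ is a component of the preimage of $\Sigma_0\cup\Sigma_1$. Suppose that two covers each contain a wall identified with $\widetilde\Sigma_i$. Their \emph{cross-join} is formed by cutting both along these walls, and gluing the left side of each to the right side of the other. It is again a cover of $E$.

\begin{lemma}\label{GearLemma}
Given a gear system, there is a positive integer $D$ such that for every $n\geq1$ there are a cover $Y_n\to E$, a smooth function $h\colon Y_n\to\mathbf{R}$, a deck transformation $\theta$, and walls $W,W'$ identified with $\widetilde\Sigma_0$, with the following properties.
\begin{itemize}
\item[(a)] $Y_n$ is connected and remains so when cut along $W$.
\item[(b)] $h$ is proper, and its derivative along the lift of $V$ is bounded below by a positive constant. Near $W$ we have $dh=N\tau$, and on $W$ we have $h=N\tau_0$.
\item[(c)] $h^{-1}(0)$ is obtained from $nN$ compact surfaces, each mapped to $E$ and taken from a finite list that does not depend on $n$, by cross-joining along the curves $\set{\tau_i=0}$. It meets $W'$ in $\set{\tau_0=0}$.
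\item[(d)] $\theta$ adds $2^nDN$ to $h$. It preserves $W$ and $W'$, and adds $2^nD$ to $\tau_0$ on $W$ and $D$ to $\tau_0$ on $W'$.
\end{itemize}
\end{lemma}

\noindent {\bf Proof:}~Let $a,b$ be positive integers with $|a-b|\leq\min\set{a,b}/N$, and put
\[ \xi=a\tau+(b-a)\eta. \]
Then $\xi(V)>0$, and $\xi$ equals $a\tau$ near $\Sigma_0$ and $b\tau$ near $\Sigma_1$. The \emph{gear} $G(a,b)$ is the infinite cyclic cover of $E$ on which $\xi$ becomes exact. Choose a lift of $\delta$, and let $h$ be the primitive of $\xi$ that vanishes at both of its ends. This function is proper. The walls through the two ends are identified with $\widetilde\Sigma_0$ and $\widetilde\Sigma_1$, and on them $h$ equals $a\tau_0$ and $b\tau_1$ respectively. We call these the \emph{marked walls}. The gear, its marked walls, and the surface $h^{-1}(0)$ depend only on the ratio $a/b$.

We claim that a gear remains connected when cut along its two marked walls. Form the graph whose vertices are the components of the preimage of $X$ and whose edges are the walls, directed by coorientations of the $\Sigma_i$. It is finite, because $\xi$ has non-zero periods on both surfaces. The deck group is transitive on the vertices. So at each vertex, and for each $i$, there are as many incoming as outgoing edges over $\Sigma_i$. Every edge over $\Sigma_i$ thus lies on a cycle of edges over $\Sigma_i$, which proves the claim.

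Put $\ell=nN$, and define $\lambda_0,\dots,\lambda_\ell$ by
\[ \lambda_{qN+r}=2^q(N+r)\qquad(0\leq r<N). \]
Then $\lambda_0=N$ and $\lambda_\ell=2^nN$. Each ratio $\lambda_j/\lambda_{j-1}$ is one of the $N$ numbers $(N+r+1)/(N+r)$. For $1\leq j\leq\ell$, let
\[ G_j=G(\lambda_{j-1},\lambda_j)~\hbox{ if $j$ is odd},\qquad G_j=G(\lambda_j,\lambda_{j-1})~\hbox{ if $j$ is even}. \]
If $1\leq j<\ell$ and $i\equiv j \pmod 2$, then $h=\lambda_j\tau_i$ on the marked wall over $\Sigma_i$ in both $G_j$ and $G_{j+1}$. Cross-join $G_j$ and $G_{j+1}$ along these walls, for every such $j$, and call the result $Y_n$. The functions $h$ fit together. Two marked walls are unused, and both lie over $\Sigma_0$ because $\ell$ is even. They are a wall $W\subset G_1$, on which $h=\lambda_0\tau_0$, and a wall $W'\subset G_\ell$, on which $h=\lambda_\ell\tau_0$. Parts (a), (b) and (c) follow.

For (d), put $D=(2N)!\,d_0d_1/N$ and $\Lambda=2^nDN$. This is a multiple of $\lambda_jd_0d_1$ for every $j$. Hence each $G_j$ has a deck transformation that adds $\Lambda$ to $h$ and preserves both marked walls. On a marked wall where $h=\lambda_j\tau_i$, it acts as the deck transformation of $\widetilde\Sigma_i$ that adds $\Lambda/\lambda_j$ to $\tau_i$. These maps therefore agree along the cross-joins, and they define $\theta$. Finally, $\Lambda/\lambda_0=2^nD$ and $\Lambda/\lambda_\ell=D$.\qed

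\smallskip\smallskip

We can now construct $H$. Take $D$ from Lemma \ref{GearLemma}, then $n_1,R,s$ from Lemma \ref{ClockLemma}, and then $P=2^{n_2}$, $\Omega$, $\omega$ and $\rho=\rho_s$ from Lemma \ref{CircuitLemma}. Put $n=n_1+n_2$ and $T=2^nD=PT_1$. Then $T\geq 2^{n_0}$, the permutation $\rho(x_2)$ moves $\omega$, and
\begin{equation}\label{dichotomy}
\rho\circ\alpha^T=\rho~\hbox{ if }\iota\notin\mathcal{L},\qquad \rho(\alpha^T(x_2))\hbox{ fixes }\omega~\hbox{ if }\iota\in\mathcal{L}.
\end{equation}

Let $A=\set{g\in\pi_1(F):\rho(\nu(g))\hbox{ fixes }\omega}$. The corresponding cover of $E$ is $E_A=F_A\times\mathbf{R}$, where $F_A\to F$ has degree at most $|\Omega|$. Let $*\in F_A\times\set{0}$ be its base point. Since $\nu(c_0)=1$, there is exactly one wall over $\Sigma_0$ for each sheet of $F_A$, and each such wall is a copy of $\widetilde\Sigma_0$. Cross-join $E_A$ and $Y_n$ along $W$ and the wall beside $*$, so that $F_A\times\set{0}$ meets this wall in $\set{\tau_0=0}$. Call the resulting connected cover $Y$. We extend $h$ over $Y$ as $N$ times the real coordinate of $E_A$.

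The function $h$ is proper on $Y$ and increases at a definite rate along the lift of $V$. So the flow of $V$ identifies $Y$ with $S\times\mathbf{R}$, where $S=h^{-1}(0)$ is a closed, connected surface. Because $V$ is tangent to $L$, the preimage of $L$ is a finite union of vertical lines. We conclude that
\begin{equation}\label{fiber}
\hbox{the preimage of $\pi_1(Y)$ in $\Gamma$ is the orbifold fundamental group of $S$,}
\end{equation}
where $S$ has a cone point of order two at each point over $L$.

Fix a point $q\in\widetilde\Sigma_0$ with $\tau_0(q)=0$. Fix also a path in $\widetilde\Sigma_0$ from $q$ to its translate with $\tau_0=D$. It projects to a loop $\gamma_0$ in $E$ that does not depend on the input, and which we may take to miss $L$. Regard $q$ as a point of $W'\cap S$, so that the path ends at $\theta(q)$. Let $\gamma$ be the conjugate of $\gamma_0$ by the projection of a path in $S$ from $*$ to $q$. We define
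\[ K=\langle\pi_1(Y),\gamma\rangle<\pi_1(E), \]
and we let $H$ be the preimage of $K$ in $\Gamma$. By (\ref{fiber}), $H$ is generated by $\gamma$ and the orbifold fundamental group of $S$.

These generators can be written down in polynomial time. Fix cell structures on $F$ and on the finitely many surfaces in Lemma \ref{GearLemma} (c). We require that they agree along the curves $\set{\tau_i=0}$, that $p$ and $q$ be vertices, and that the cone points lie in the interiors of distinct 2--cells. Join the image of each vertex to $p$ by a fixed path that misses $L$. Each directed edge then determines one of finitely many elements of $\Gamma$. The induced cell structure on $F_A$ can be read off from $\rho$, and so we obtain a labeled cell structure on $S$ with $O(n+|\Omega|)$ cells. Its 1--skeleton carries the orbifold fundamental group. A spanning tree now gives $O(n+|\Omega|)$ words of length $O(n+|\Omega|)$, including one for $\gamma$, that generate $H$.

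It remains to identify $K$. Let $E_K$ be the corresponding cover of $E$. There is a covering map $Y\to E_K$, and it identifies $q$ with $\theta(q)$.

Suppose first that $\iota\notin\mathcal{L}$. By (\ref{conj}) and (\ref{dichotomy}), $t^T$ normalizes $A$. It thus defines a deck transformation of $E_A$, which preserves the wall beside $*$ and adds $T$ to $\tau_0$ there. By Lemma \ref{GearLemma} (d), this extends $\theta$ to a deck transformation of $Y$ that adds $NT$ to $h$. It follows that $E_K=Y/\langle\theta\rangle$, which is compact. The lift of $t^j$ starting at $*$ changes $h$ by $Nj$, so it closes up in $E_K$ only if $T$ divides $j$. Hence $H$ has finite index, and $t^j\notin H$ for $0<j<2^{n_0}$.

Suppose now that $\iota\in\mathcal{L}$. We show in three steps that $K=\pi_1(E)$.

\smallskip

\noindent\emph{Step 1: $t^T\in K$.} Let $Y^0\subset Y$ be $Y_n$ cut along $W$, together with collars in $E_A$ of its two boundary components. We take the collars wide enough that $*\in Y^0$. This set is connected by Lemma \ref{GearLemma} (a), and $\theta$ extends over it by translating the collars. The map $Y^0\to E_K$ and its composition with $\theta$ are two lifts of the same map to $E$. They agree at $q$, so they agree at $*$. Since $\theta(*)$ is the endpoint of the lift of $t^T$ starting at $*$, we have $t^T\in K$.

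\smallskip

\noindent\emph{Step 2: a point of $G_1$ is identified with a point of $E_A$.} Let $x$ be a loop in $F\cap X$, based at $p$, with $\nu(x)=x_2$. By (\ref{conj}) and (\ref{dichotomy}), $t^Txt^{-T}$ lies in $A$. This loop stays in $X$, so cross-joining does not affect its lift, and it lies in $\pi_1(Y)$. Step 1 now gives $x\in K$. On the other hand $x\notin A$, so the lift of $x$ starting at $*$ ends at a point $*'\neq *$ of $F_A\times\set{0}$. The points $*$ and $*'$ have the same image in $E_K$.

Let $\kappa$ be a short arc in $F$ that starts at $p$ and crosses $c_0$ once. Its lift starting at $*$ passes through the cross-join and ends in $G_1$. Its lift starting at $*'$ crosses a different wall, which was not cut, and ends in $E_A$. The two endpoints have a common image $p'\in E_K$.

\smallskip

\noindent\emph{Step 3: $E_K=E$.} Let $B<\pi_1(X)$ be the group of loops that lift to closed loops at $p'$. The gear $G_1$ is defined by $\xi=N\tau+\eta$, so $B$ contains the kernel of $\xi$ on $\pi_1(X)$. Let $\beta$ be a loop in $(F\cap X)\setminus Z$ that runs once around the $u_2$--direction. As $\nu(\beta)=1$, every lift of $\beta$ to $F_A$ is closed, and so $\beta\in B$. As $\xi(\beta)=1$, it follows that $B=\pi_1(X)$.

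The equality $\xi(\beta)=1$ also shows that the preimage $X_1$ of $X$ in $G_1$ is connected. We have just seen that the image of $X_1$ in $E_K$ has degree one over $X$. Now $G_1$ has $N$ walls over $\Sigma_0$ and $N+1$ walls over $\Sigma_1$, and only one of each kind was cut. So over each $\Sigma_i$ there is a wall of $Y$ with $X_1$ on both sides. In $E_K$, the degree one copy of $X$ is therefore glued to itself across both surfaces. Since $E_K$ is connected, $E_K=E$.

\smallskip

Thus $H=\Gamma$ when $\iota\in\mathcal{L}$, and the proof is complete.\qed\\[\baselineskip]

\noindent{\bf Remarks:}~(1)~All the subgroups $H_\iota$ have finite index, and in particular they are quasiconvex. So the two problems remain hard under the promise that the input subgroup has finite index. Theorem \ref{precise} also shows that it is $\PS$--hard to distinguish index $1$ from very large index.\\[\baselineskip]

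\noindent (2)~The deduction of Theorem \ref{precise} applies to every finite index subgroup of $\Gamma$. Hence the membership problem is $\PS$--hard for every lattice commensurable with $\pi_1(M)$.\\[\baselineskip]

\noindent (3)~The proof of Theorem \ref{orbifold} is unchanged if cone points are replaced by punctures. So Theorem \ref{main} also holds for $E\setminus L$. This is a finite volume hyperbolic 3--manifold with one cusp, and its fundamental group is free-by-cyclic.

\section{An unconditional bound for all closed hyperbolic 3--manifolds}

In a non-abelian free group or a hyperbolic surface group, a subgroup of finite index with $n$ generators has index $O(n)$. For 3--manifold groups the number of generators does not bound the index, because of cyclic covers of bundles. The evident generators of those covers, however, include a word whose length is comparable to the index. We show that all the generators can be short. Only the simulation of circuits required a special manifold in \S 3, and the rest of the construction is always available.

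\begin{theorem}\label{allcase}
Let $M$ be a closed, orientable, hyperbolic 3--manifold, and fix a finite generating set of $\pi_1(M)$. There is a constant $C$ such that, for every $n\geq 1$, some subgroup of finite index at least $2^n$ is generated by at most $Cn$ words, each of length at most $Cn$.
\end{theorem}

In particular, any procedure that builds the coset graph, such as coset enumeration or folding, takes at least $2^{c\sqrt{m}}$ steps on some inputs of total length at most $m$, for a constant $c>0$ and all large $m$.

\smallskip\smallskip

\noindent{\bf Proof:}~It suffices to treat a finite cover of $M$. Take $E,\Sigma_0,\Sigma_1$ from Theorem \ref{summary} (c). Let $\tau$ be the 1--form of a fibration of $E$, and choose $V$ with $\tau(V)=1$. If $\tau$ were exact on $\Sigma_i$, then $\pi_1(\Sigma_i)$ would be a closed surface subgroup of the fiber group. It would then have finite index in the fiber group, which is impossible for a quasi-Fuchsian group.

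The retraction shows that $[\Sigma_0]$ and $[\Sigma_1]$ are independent in $H_2(E;\mathbf{Q})$, so the complement of the two surfaces is connected. It also shows that
\[ H^1(E;\mathbf{Z})\longrightarrow H^1(\Sigma_0;\mathbf{Z})\oplus H^1(\Sigma_1;\mathbf{Z}) \]
is onto. Hence there is a closed 1--form $\eta$, with integral periods, that equals $0$ near $\Sigma_0$ and $\tau$ near $\Sigma_1$. We have found a gear system on $E$.

Apply Lemma \ref{GearLemma}. By (b), $Y_n$ is the product of $S=h^{-1}(0)$ with $\mathbf{R}$. By (d), $Y_n/\langle\theta\rangle$ is a finite cover of $E$. It contains $W/\langle\theta\rangle$, which covers $\Sigma_0$ with degree $2^nD/d_0\geq 2^n$. Its fundamental group is generated by $\pi_1(S)$ and the image of a path in $W'$ from a point $q\in S$ to $\theta(q)$. By (d), this path can be chosen independently of $n$. By (c), $S$ has a cell structure with $O(n)$ cells whose edges are labeled by a fixed finite subset of $\pi_1(E)$, as in \S 3. A spanning tree based at $q$ gives the required generators.\qed

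\end{document}
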